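# Every finite risk-sensitive game with partial observation has a computable long-run value

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite partially observable Markov decision processes (POMDPs), and finite zero-sum games with arbitrary private signals, under exponential utility with risk parameter $\gamma\ne0$. We make no ergodicity, positivity or small-risk assumption. We prove that the normalized finite-horizon values converge and that the normalized discounted values converge. Both limits, and the optimal long-run average cost, can be computed to any accuracy. In a POMDP, $\varepsilon$-optimal finite-state controllers exist and can be computed. For $\gamma=0$, convergence in games and computability in POMDPs are both known to fail. Our convergence rate is a power of $1/\log N$, and a seven-state POMDP shows that a rate of this form is unavoidable. The main tool is an online compression theorem for products of max-plus matrices.

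## 1. Introduction

### The model

A *game* has a finite state set $X$, finite action sets $A^1,A^2$, finite signal sets $Y^1,Y^2$, an initial law $p$, a transition kernel $P$ and a cost function $c$. At stage $t$, players Min and Max simultaneously choose actions $a^1_t,a^2_t$. The cost $c_t=c(x_t,a^1_t,a^2_t)$ is incurred, and $(x_{t+1},y^1_t,y^2_t)$ is drawn from $P(\cdot\mid x_t,a^1_t,a^2_t)$. Each player observes and remembers only his own actions and signals, and may randomize. A *POMDP* is a game in which Max has one action.

Fix $\gamma\neq0$ and put $S_N=c_1+\dots+c_N$. For strategies $\sigma$ of Min and $\tau$ of Max, the certainty equivalent of the cost is
$$\mathrm{CE}_N(\sigma,\tau)=\frac1\gamma\log \mathbb E^{\sigma,\tau}e^{\gamma S_N}.$$
The minimax theorem, applied to $\mathbb Ee^{\gamma S_N}$, shows that the $N$-stage game has a value $v_N$. By truncation, the game with $\sum_{t\ge1}\beta^{t-1}c_t$ in place of $S_N$ has a value $v^\beta$ for $0<\beta<1$. The *optimal average cost* and its analogue for a finite window of horizons are
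$$J=\inf_\sigma\limsup_{N\to\infty}\sup_\tau\frac{\mathrm{CE}_N(\sigma,\tau)}N,\qquad 
\psi(s,t)=\min_\sigma\max_{s\le N\le t}\max_\tau\frac{\mathrm{CE}_N(\sigma,\tau)}N .$$
For POMDPs, $J$ is the standard risk-sensitive average criterion.

### Results

**Theorem 1.** Consider any game and any $\gamma\ne0$. Put $\nu=1/((|X|+1)^2+1)$. There is a constant $\kappa$, computable from the data, such that the following hold.

- (a) The limit $v_\infty=\lim v_N/N$ exists, and $|v_N/N-v_\infty|\le\kappa(\log N)^{-\nu}$ for $N\ge2$.
- (b) If $\gamma<0$, then $J=v_\infty$. If $\gamma>0$, then $|\psi(N,N^2)-J|\le\kappa(\log N)^{-\nu}$ for $N\ge 2$.
- (c) The limit $\lim_{\beta\uparrow1}(1-\beta)v^\beta$ exists.
- (d) There is an algorithm that, given rational data and $\varepsilon>0$, computes $v_\infty$, $J$ and the limit in (c) within $\varepsilon$.

A *finite-state controller* is a deterministic finite automaton that reads signals and outputs actions.

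**Theorem 2.** In every POMDP with $\gamma\neq0$, and for every $\varepsilon>0$, some finite-state controller has average cost at most $J+\varepsilon$. For rational data, such a controller can be computed.

**Theorem 3.** There is a POMDP with seven states and $\gamma=1$ such that
$$v_\infty-\frac{v_N}N\ge \frac1{2\lceil\log_2N\rceil^2}\qquad\text{for all }N\ge2.$$

The window in (b) is needed, because $J$ can exceed $v_\infty$. For example, let a hidden fair bit $x$ be drawn once, and let the controller operate one irreversible switch. The stage cost is $x$ before the switch and $1-x$ after it. For $\gamma>0$ this gives $v_\infty=1/2$ and $J=1$.

The theorems concern finite models and exponential utility. The algorithms are not practical, and we do not claim that the exponent $\nu$ is optimal.

### Previous results

*Risk-sensitive control.* Bäuerle and Rieder [3] solve finite-horizon and discounted risk-sensitive POMDPs by dynamic programming, extending the information-state method of [17]. Bhabak and Saha [4] treat discounted games. The average criterion under partial observation has been studied since the 1990s, under positivity or ergodicity-type hypotheses [5, 14, 15]. Arbitrary communication structures have been handled under full observation [6]. To my knowledge, Theorems 1 and 2 are new even for risk-averse POMDPs.

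*The risk-neutral case.* POMDPs have a long-run value [21] and finite-memory $\varepsilon$-optimal strategies [8], but no algorithm approximates this value [18]. Mertens [19] conjectured that the normalized values converge in every finite game with signals. Ziliotto [22] refuted this, even for public signals. Recent positive results assume a Doeblin condition [7] or revealing signals [1]. Theorem 1 shows that the risk-sensitive form of Mertens' conjecture holds for every $\gamma\ne0$.

*Matrix products.* The closest unconditional result is that the minimal growth rate of products of max-plus matrices can be approximated [11, 12]. This corresponds to one player who receives no signals. With an opponent, exact threshold problems are undecidable [2, 13].

### Method

Section 2 shows that a long word of max-plus matrices can be compressed online, by any factor, using only pushes and pops on a stack. Either player can therefore use a short-horizon strategy over any longer horizon, by applying it to the stack (Section 3). Section 4 reduces the stochastic game to a max-plus game. Private signals can be handled because, under exponential utility, Max can *guess* the information he lacks at negligible cost.

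Throughout, $\kappa$ denotes a computable constant that depends only on the game, and $\kappa_d$ one that depends only on $d$. Both may change from line to line.

## 2. Online compression of max-plus products

We use $d\times d$ matrices over $\mathbb R\cup\{-\infty\}$, with $d\ge 2$, and the product
$$(AB)(x,y)=\max_z\,\big(A(x,z)+B(z,y)\big).$$
For $t\ge0$, the matrix $tA$ is obtained by multiplying the finite entries of $A$ by $t$. The *support* of $A$ is $0A$. If $A$ and $B$ have the same support, $\|A-B\|$ is the largest absolute difference between corresponding finite entries. Otherwise it is $\infty$. Then
$$t(AB)=(tA)(tB),\qquad \|AB-A'B'\|\le\|A-A'\|+\|B-B'\|.$$

Let $\Sigma$ be an alphabet, possibly infinite. Assign to each letter $a$ a matrix $M(a)$ whose finite entries lie in $[-1,1]$. Write $M(w)$ for the product along a word $w$, and $[w]$ for its support.

We assume there is a *clock*: an index $o$ such that every $M(a)$ has entry $1$ at $(o,o)$ and $-\infty$ elsewhere in that row and column. Then
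$$\big||w|-\mu|v|\big|\le\|M(w)-\mu M(v)\|. \tag{1}$$
Consequently, for nonempty $w$ and $\delta<1$,
$$\|M(w)-\mu M(v)\|\le\delta|w|\quad\Longrightarrow\quad\Big\|\frac{M(w)}{|w|}-\frac{M(v)}{|v|}\Big\|\le2\delta. \tag{2}$$

A *shadow* on a prefix-closed language is a map $\pi$ from that language to words such that $\pi$ fixes the empty word and $\pi(wa)$ is always a prefix of $\pi(w)a$.

**Theorem 4.** For every $\varepsilon\in(0,1]$ and every $\lambda\ge1$ there is a shadow $\pi$ on $\Sigma^*$ such that, for all $w$,
$$\|M(w)-\lambda M(\pi w)\|\le\varepsilon|w|+C(\varepsilon)\lambda,\qquad C(\varepsilon)=\exp\big(\kappa_d\,\varepsilon^{-(d^2+1)}\big).$$

It is essential that $C(\varepsilon)$ depends neither on $\lambda$ nor on $\Sigma$.

### 2.1 A variable multiplier

The first lemma removes the additive error by letting the multiplier grow with the word. Its pigeonhole argument over scales resembles the one used in competitive-ratio approximation schemes [16].

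**Lemma 5.** Let $1/\eta\ge14$ and $T\ge1$ be integers, and let $\mathcal G$ be a prefix-closed language. Suppose that for every $\mu\ge1$ there is a shadow $\pi_\mu$, defined on all factors of words of $\mathcal G$, such that
$$\|M(u)-\mu M(\pi_\mu u)\|\le\eta|u|+\eta T\mu\quad\text{whenever }wu\in\mathcal G\text{ and } |u|\le|w|.$$
Put $R=(3/\eta)^{d^2}$ and $K=2^{2R/\eta}T$. Then for every $\lambda\in[1,\infty]$ there are a shadow $\pi$ on $\mathcal G$ and finite numbers $\mu(w)\in[1,\lambda]$ such that:

- (i) $\|M(w)-\mu(w)M(\pi w)\|\le7\eta|w|$;
- (ii) $\mu(w)=\lambda$ or $|w|\le K\mu(w)$;
- (iii) $|w|\ge T\mu(w)$ whenever $|w|\ge T$.

*Proof.* For $|w|\le T$, put $\pi w=w$ and $\mu(w)=1$.

Call $t=T,2T,4T,\dots$ *checkpoints*. At a checkpoint, having read $w$, we hold a pair $(v,\ell)$ with $v=\pi w$ and $\mu=\mu(w)=t/\ell$. We maintain
$$\ell\ge T,\qquad 1\le\mu\le\lambda,\qquad \|M(w)/t-M(v)/\ell\|\le6\eta. \tag{3}$$
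At the first checkpoint the pair is $(w,T)$.

For $|u|<t$, put $\pi(wu)=v\,\pi_\mu(u)$ and keep the multiplier $\mu$. Since $T\mu\le t$, for $|u|\le t$ we have
$$\|M(wu)-\mu M(v\,\pi_\mu u)\|\le7\eta t+\eta|u|.$$
This gives (i), and $\ell\ge T$ gives (iii).

When $|u|=t$, the tentative new pair $(v',\ell')=(v\,\pi_\mu u,2\ell)$ satisfies (3) with $4\eta$ in place of $6\eta$. In particular, the finite entries of $M(v')/\ell'$ lie in $[-2,2]$. Partition the set of such matrices into at most $R$ cells of diameter at most $2\eta$. We now adjust the tentative pair, changing its normalized matrix by at most $2\eta$. The rule has two phases.

*Phase I.* We keep a list of pairs $(v_i,2^iT)$, $0\le i\le j$, ending with the current pair. Each $v_i$ is a prefix of the next, and the matrices $M(v_i)/(2^iT)$ lie in distinct cells. Thus $j<R$.

- If $M(v')/\ell'$ lies in a new cell, append $(v',\ell')$ to the list.
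- If it lies in the cell of entry $i$ and $2t/(2^iT)\le\lambda$, delete all entries after entry $i$. That entry becomes the current pair.
- Otherwise, pass permanently to Phase II, starting at this checkpoint. In this case $\lambda<2t/T\le2^R\mu$.

*Phase II.* Keep $v'$, replace $\mu$ by $\mu'=\min(\lambda,(1+\eta)\mu)$, and replace $\ell'$ by $2t/\mu'$.

Both rules preserve (3) and the shadow property. In Phase I we have $\ell\le2^{R-1}T$. Since $(1+\eta)^{1/\eta}\ge2$, the multiplier reaches $\lambda$ after at most $R/\eta$ checkpoints of Phase II. At each of these, $\ell$ at most doubles. So $2\ell\le K$ as long as $\mu<\lambda$. Before the next checkpoint the length is less than $2\ell\mu$, which gives (ii). ∎

### 2.2 An online factorization

We attach labels from $\{1,\dots,2^{d^2}\}$ to the positions of a word. The map $M$ ignores labels. A *$k$-block* is a labelled word whose last label is $k$ and whose other labels are smaller. A labelled word is *regular* if, for every $k$ and every factor $u_0u_1\cdots u_m$ made of $k$-blocks,
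$$[u_i][u_j]=[u_i]\qquad(1\le i,j\le m). \tag{4}$$
Factors of regular words are regular.

The next lemma is Colcombet's deterministic version [10] of Simon's factorization theorem. We include a proof.

**Lemma 6.** Every word has a regular labelling in which each label depends only on the prefix ending at that position.

*Proof.* Let $\mathcal S$ be the finite monoid of supports. List its $\mathcal J$-classes (classes of elements generating the same two-sided ideal) as $\mathcal J_1,\mathcal J_2,\dots$, so that each union $\bigcup_{l>i}\mathcal J_l$ is an ideal. Number the elements of $\mathcal S$ compatibly with this order, and use these numbers as labels.

Let $\mathcal W_i$ consist of the empty word and the words with support in $\mathcal J_1\cup\dots\cup\mathcal J_i$. It is closed under factors. We label its words by induction on $i$, using only elements of these classes. The case $i=0$ is trivial.

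Cut $w\in\mathcal W_i$ from the left into shortest pieces outside $\mathcal W_{i-1}$, followed by a remainder in $\mathcal W_{i-1}$. Label the last position of each piece by the support of the prefix of $w$ ending there. Label the rest of each piece, and the remainder, by the rule for $\mathcal W_{i-1}$.

Condition (4) for the old labels holds by induction. Every factor of $w$ that contains a piece has support in $\mathcal J_i$. So if two positions have the same new label $s\in\mathcal J_i$, the factor between them has a support $f\in\mathcal J_i$ with $sf=s$. In a finite monoid, if $s$ and $f$ are $\mathcal J$-equivalent and $s\in\mathcal Sf$, then $f\in\mathcal Ss$. (This is the standard stability property.) Hence $sf'=s$ implies $ff'=f$, which gives (4). ∎

### 2.3 Proof of Theorem 4

Let $\mathcal R_k$ be the set of regular words with labels at most $k$. Let $H_k(\varepsilon,C)$ be the statement that, for every $\lambda\ge1$, some shadow on $\mathcal R_k$ satisfies
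$$\|M(w)-\lambda M(\pi w)\|\le\varepsilon|w|+C\lambda.$$
The statement $H_0(\varepsilon,1)$ is trivial. We will show that, for integers $1/\eta\ge14$ and for $C\ge1$,
$$H_{k-1}(\eta,C)\ \Longrightarrow\ H_k\Big(9d\eta,\ C\exp\big((4/\eta)^{d^2+1}\big)\Big). \tag{5}$$
This implies the theorem. Indeed, we may assume that $1/\varepsilon$ is an integer. Apply (5) $2^{d^2}$ times, starting from $\eta=\varepsilon(9d)^{-2^{d^2}}$, and then use Lemma 6.

So assume $H_{k-1}(\eta,C)$ and fix $\lambda$. "Block" will mean $k$-block.

**Step 1: grouping blocks.** Define a shadow $\pi_\mu$ on $\mathcal R_k$ as follows. Keep every letter labelled $k$. On each stretch without such letters, use afresh the shadow given by $H_{k-1}$ with multiplier $\mu$. If $u$ has $m$ letters labelled $k$, the error is at most $\eta|u|+2(m+1)C\mu$.

Call a nonempty product of blocks *closed* if its last block has at most $\eta$ times its total length. A closed word has at least two blocks. Let $\mathcal G$ be the set of words in $\mathcal R_k$ with no closed proper prefix.

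Suppose that $wu\in\mathcal G$, that $|u|\le|w|$, and that $u$ has $m$ letters labelled $k$. Apart from the first and the last, the blocks ending at these letters lie inside $u$ and are longer than $\eta|w|$. Hence $m\le1/\eta+2$, and the error of $\pi_\mu$ on $u$ is at most $\eta|u|+3C\mu/\eta$.

Lemma 5 therefore applies with $T=\lceil3C/\eta^2\rceil$. Let $\pi$, $\mu(\cdot)$ and $K$ be as given there. If $\mu(u)<\lambda$, then $|\pi u|\le2K$ by (1), (i) and (ii). So every $u\in\mathcal G$ satisfies
$$\|M(u)-\lambda M(\pi u)\|\le7\eta|u|+2K\lambda. \tag{6}$$

Every $w\in\mathcal R_k$ factors online as $U_0U_1\cdots U_n\,r$, where the $U_i\in\mathcal G$ are closed and $r$ has no closed prefix. Until $U_0$ is complete we use $\pi$, and (6) is enough. Afterwards, put
$$A_i=M(U_i),\qquad t_i=|U_i|,\qquad\mu_i=\mu(U_i),$$
and let $e$ be the support of the last block of $U_0$.

By (4), $ee=e$, and $e[U_i]e=e$ for $i\ge1$. The last block $b$ of any $U_i$ satisfies $[b]e=[b]$ and $\|M(b)-[b]\|\le|b|\le\eta t_i$. Therefore
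$$\|A_i-A_ie\|\le2\eta t_i\qquad(i\ge0). \tag{7}$$
For $i\ge1$, put $B_i=eA_ie$, which has support $e$. Let $z_i$ be the vector of its finite diagonal entries. Each coordinate of $z_i$ has absolute value at most $t_i$, and its clock coordinate equals $t_i$.

**Step 2: keeping or dropping groups.** When $U_i$ is complete, for $i\ge1$, we choose a number $\chi_i\in\{0,\lambda/\mu_i\}$. Put
$$\Delta_i=\sum_{j=1}^i(\chi_j-1)z_j.$$
If $\mu_i=\lambda$, take $\chi_i=1$. Otherwise choose $\chi_i$ to minimize the Euclidean norm $|\Delta_i|$.

In the second case $t_i\le K\mu_i$. Comparing with the random choice of $\chi_i$ that has mean $1$, we get
$$|\Delta_i|^2\le|\Delta_{i-1}|^2+\frac\lambda{\mu_i}\,d\,t_i^2\le|\Delta_{i-1}|^2+dK\lambda t_i.$$
Put $D=\eta|w|+dK\lambda/\eta$, so that $D^2\ge dK\lambda|w|$. Then, for all $i$,
$$|\Delta_i|\le D,\qquad|\chi_i-1|\,t_i\le K\lambda\le D. \tag{8}$$

Define $\Pi w$ to be the concatenation of $\pi U_0$, the words $\pi U_i$ with $i\ge 1$ and $\chi_i>0$, and $\pi r$. This is a shadow, because dropping $U_i$ pops a suffix at the moment $U_i$ is completed.

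**Step 3: the error.** We claim that
$$\|B_1\cdots B_n-(\chi_1B_1)\cdots(\chi_nB_n)\|\le(3d-1)D. \tag{9}$$
Corresponding entries of the two products are maxima over the same walks in the transitive directed graph $e$. So it suffices to compare the two weights of one walk.

Since $B_i=eB_ie$, all entries of $B_i$ within one strongly connected component are equal, and their common value is a coordinate of $z_i$. A walk changes component at most $d-1$ times. By (8), each such step changes the weight by at most $D$. The other steps form at most $d$ runs inside components. Each run changes the weight by a coordinate of some $\Delta_j-\Delta_i$, hence by at most $2D$. This proves (9).

Now put
$$Q=A_0e\,B_1\cdots B_n\,M(r),\qquad Q'=A_0e\,(\chi_1B_1)\cdots(\chi_nB_n)\,M(r).$$
Since $ee=e$ and $0B_i=e$,
$$Q=(A_0e)\cdots(A_ne)M(r),\qquad Q'=(A_0e)\Big(\prod_{i\ge1,\ \chi_i>0}\chi_i(A_ie)\Big)M(r).$$
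By (7), $\|M(w)-Q\|\le2\eta|w|$. By (9), $\|Q-Q'\|\le(3d-1)D$.

For $\chi_i>0$, (7) and Lemma 5(i) give
$$\|\chi_i(A_ie)-\lambda M(\pi U_i)\|\le9\eta\chi_it_i.$$
The clock coordinate in (8) gives $\sum_{i\ge1}\chi_it_i\le\sum_{i\ge1}t_i+D$. Using (6) for $U_0$ and $r$, and (7) for $U_0$, we obtain
$$\|Q'-\lambda M(\Pi w)\|\le9\eta(|w|+D)+4K\lambda.$$
Adding the three bounds,
$$\|M(w)-\lambda M(\Pi w)\|\le11\eta|w|+3dD+4K\lambda\le9d\eta|w|+\frac{4d^2K}\eta\lambda .$$
Finally,
$$4d^2K/\eta\le16d^2\eta^{-3}2^{2R/\eta}C\le C\exp\big((4/\eta)^{d^2+1}\big).$$
This proves (5). ∎

## 3. Max-plus games

A *max-plus game* is deterministic and has perfect information. In each round Min chooses $i$ from a nonempty set $I$, and then Max chooses $h$ from a finite set $H$. The letter $(i,h)$ carries an $X\times X$ matrix whose finite entries lie in $[-W,W]$. We require the game to be *nonblocking*: for every $i$ and $x$, there is an $h$ for which row $x$ has a finite entry.

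Fix a nonempty set $X_0\subseteq X$ and put
$$f(w)=\max_{x\in X_0,\ x'\in X}M(w)(x,x'),$$
$$\Gamma(n,n')=\inf_\sigma\sup\Big\{\frac{f(w)}{|w|}: w\text{ is consistent with }\sigma,\ n\le|w|\le n'\Big\}.$$
Here $\sigma$ ranges over Min's pure strategies. Nonblocking gives $|\Gamma|\le W$.

**Proposition 7.** Let $d=|X|+1$. For integers $n\ge2$, the following hold with $\delta_n=\kappa_dW(\log n)^{-\nu}$.

- (i) $|\Gamma(m,m)-\Gamma(n,n)|\le\delta_n$ for all integers $m\ge n$.
- (ii) $\Gamma(\lambda n/2,\,2\lambda n')\ge\Gamma(n,n')-\delta_n$ for all integers $n'\ge n$ and all $\lambda\ge1$.
- (iii) If $n'\ge n^2$, Min has a strategy that ensures $f(w)/|w|\le\Gamma(n,n')+\delta_n$ for all $|w|\ge2n$.

*Proof.* Rescale so that $W=1$, and adjoin a clock. Small $n$ are covered by enlarging $\kappa_d$. For larger $n$, choose an integer $1/\varepsilon\ge14$ of order $(\log n)^\nu$ such that
$$C(\varepsilon)\le\varepsilon n,\qquad4\cdot2^{2R/\varepsilon}\le n,\qquad\text{where }R=(3/\varepsilon)^{d^2}.$$

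Given a strategy $\sigma$ of either player and a shadow $\pi$, let $\sigma\circ\pi$ be the strategy that acts after $w$ as $\sigma$ acts after $\pi w$. Two facts follow by induction on $|w|$:

- If $w$ is consistent with $\sigma\circ\pi$, then $\pi w$ is consistent with $\sigma$.
- Every prefix of $\pi w$ is the shadow of a prefix of $w$.

(i) Apply Theorem 4 with $\lambda=m/((1-2\varepsilon)n)$. For $|w|=m$ it gives $\|M(w)/\lambda-M(\pi w)\|\le2\varepsilon n$. By (1), $(1-4\varepsilon)n\le|\pi w|\le n$.

Suppose $\sigma$ guarantees Min a payoff $f\le gn$ at length $n$, and let $w$ be consistent with $\sigma\circ\pi$. By nonblocking, $\pi w$ extends to length $n$, consistently with $\sigma$, while $f$ falls by at most $4\varepsilon n$. Hence $f(w)/\lambda\le(g+6\varepsilon)n$.

Suppose instead that $\tau$ guarantees Max a payoff $f\ge gn$ at length $n$. Any extension of $\pi w$ to length $n$ raises $f$ by at most $4\varepsilon n$. So $\tau\circ\pi$ guarantees $f(w)/\lambda\ge(g-6\varepsilon)n$.

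Games of finite length are determined, by backward induction. Thus $|(1-2\varepsilon)\Gamma(m,m)-\Gamma(n,n)|\le6\varepsilon$, which gives (i).

(ii) Let $g<\Gamma(n,n')$. By determinacy, Max has a strategy $\tau$ under which every play has a prefix $v$ with $n\le|v|\le n'$ and $f(v)>g|v|$. Take $\pi$ from Theorem 4 and let Max use $\tau\circ\pi$.

By (1), the shadow has length at least $n'$ at time $\lfloor2\lambda n'\rfloor$. So by that time some prefix $w$ of the play has such a word $v$ as its shadow. By (1) again, $\lambda n\le(1+\varepsilon)|w|+\varepsilon\lambda n$, so $|w|\ge\lambda n/2$. Therefore $\|M(w)-\lambda M(v)\|\le3\varepsilon|w|$. Now (2) gives $f(w)/|w|\ge g-6\varepsilon$.

(iii) By Theorem 4, Lemma 5 applies with $\mathcal G=\Sigma^*$, $\eta=\varepsilon$, $T=2n$ and $\lambda=\infty$. For $|w|\ge2n$ it gives $2n\le|w|/\mu(w)\le n^2/2$. By (1), $n\le|\pi w|\le n^2$. If $\sigma$ is $\varepsilon$-optimal for $\Gamma(n,n')$, then (2) shows that $\sigma\circ\pi$ ensures $f(w)/|w|\le\Gamma(n,n')+15\varepsilon$. ∎

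## 4. Reduction to a max-plus game

In this section $\gamma=1$ and $0\le c\le\bar c$. Let $p_*$ be the smallest positive entry of $p$ and $P$, and let $X_0$ be the support of $p$.

Divide time into *periods* of $L$ stages. Let $H=(A^1\times Y^1)^L$ be the set of Min's histories within one period. A pure one-period strategy of Min has an indicator vector in $\{0,1\}^H$, marking the histories consistent with it. Let $\mathcal P$ be the convex hull of these vectors. Its points represent Min's randomized one-period strategies.

Let $\mathcal Q$ be the finite set of Max's pure one-period strategies. Suppose a period starts in state $x$, Max uses $q\in\mathcal Q$, and Min plays the actions listed in $h$. Define
$$G_q(x,h,x')=\mathbb E\big[e^{S_L};\ \text{Min's history is }h,\ x_{L+1}=x'\big].$$
If Min uses $r\in\mathcal P$ instead, the same expectation equals $r(h)G_q(x,h,x')$. Every positive value of $G_q$ is at least $p_*^L$, and
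$$1\le\sum_{h,x'}r(h)G_q(x,h,x')\le e^{L\bar c}. \tag{10}$$

We define a max-plus game with
$$W=L\big(\bar c+\log(2|A^1||Y^1|/p_*)\big).$$
A move of Min consists of a point $r\in\mathcal P$ and matrices $(M_h)_{h\in H}$, with finite entries in $[-W,W]$, that satisfy the Kraft-type inequality
$$\sum_{h,x'}r(h)G_q(x,h,x')\,e^{-M_h(x,x')}\le1\qquad\text{for all }x,q. \tag{11}$$
Here $0\cdot\infty=0$. Max then chooses $h$, and the matrix of the round is $M_h$.

Such moves exist, for instance with all entries equal to $W$. By (10) and (11), the game is nonblocking. Write $\Gamma_L$ for its function $\Gamma$.

**Lemma 8.** For every max-plus strategy $\hat\sigma$ of Min there is a strategy $\sigma$ in the original game such that, for all $m$ and $\tau$,
$$\mathrm{CE}_{mL}(\sigma,\tau)\le\max\{f(w):|w|=m,\ w\text{ is consistent with }\hat\sigma\}.$$

*Proof.* In each period Min uses the point $r$ prescribed by $\hat\sigma$, and treats his observed history as Max's move. We may assume that $\tau$ is pure. Let $Z_m$ be the sum of the entries $M_h(x,x')$ along the first $m$ realized periods. By (11), $\exp(S_{mL}-Z_m)$ is a supermartingale. Also $Z_m\le f(w)$ for the realized word $w$. ∎

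**Lemma 9.** Let $1\le n\le n'$. Suppose some $\sigma$ satisfies $\mathrm{CE}_{mL}(\sigma,\tau)\le gm$ for all $\tau$ and all $n\le m\le n'$. Then
$$\Gamma_L(n,n')\le g+\kappa\log(1+n'L).$$

*Proof.* Put $i_0=\lceil\log_2(|X|e^{n'L\bar c})\rceil$, and define
$$\mathcal M=\{0,2^{-i_0},\dots,2^{-1},1\}^X,\qquad\Lambda=3|X||\mathcal M|.$$
Then $\log\Lambda\le\kappa\log(1+n'L)$. Let $\theta_m=(e^{g+1}\Lambda)^{-m}$ for $n\le m\le n'$, and $\theta_m=0$ otherwise. Put $\Theta_j=\sum_{m>j}\theta_m$.

**Step 1: an informed opponent.** We first consider the payoff $\sum_m\theta_me^{S_{mL}}$ when Max is told the whole past at the start of each period. We derive the usual recursion for one-sided information (compare [20]).

Put $\mathcal K_{n'}=\{0\}\subset\mathbb R^X$. For $j<n'$, let $\mathcal K_j$ be the set of vectors $\alpha\in[\Theta_j,\ \Theta_je^{(n'-j)L\bar c}]^X$ for which there are $r\in\mathcal P$ and $\alpha_h\in\mathcal K_{j+1}$ with
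$$\alpha(x)\ge\max_q\sum_{h,x'}r(h)G_q(x,h,x')\big(\theta_{j+1}+\alpha_h(x')\big)\qquad\text{for all }x. \tag{12}$$
By (10), the right side of (12) lies in the stated interval.

If $\mathcal K_{j+1}$ is nonempty, compact and convex, then so is the set of arrays $\big(r(h)(\theta_{j+1}+\alpha_h)\big)_{h\in H}$. For convexity, mix the points $r$, and mix the vectors $\alpha_h$ with the corresponding conditional weights. It follows by induction that every $\mathcal K_j$ is nonempty, compact and convex.

For $\mu\in\mathbb R_+^X$, put $V_j(\mu)=\min_{\alpha\in\mathcal K_j}\langle\mu,\alpha\rangle$ and $|\mu|=\sum_x\mu(x)$. For a family $\xi=(\xi_x)_{x\in X}$ of probability laws on $\mathcal Q$, put
$$\mu^{\xi,h}(x')=\sum_{x,q}\mu(x)\xi_x(q)G_q(x,h,x').$$
The minimax theorem, applied to $\xi$ and the convex set of arrays above, gives
$$V_j(\mu)=\max_\xi\min_{r\in\mathcal P}\sum_hr(h)\Big(\theta_{j+1}|\mu^{\xi,h}|+V_{j+1}(\mu^{\xi,h})\Big). \tag{13}$$
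Let $\xi^{j,\mu}$ attain the maximum.

**Step 2: guessing the information.** In the original game, let Max use the following strategy $\tau$. In period $j+1$ he draws $(\hat x,\hat\mu)$ uniformly from $X\times\mathcal M$, independently of the past. He then draws $q$ from $\xi^{j,\hat\mu}_{\hat x}$. The resulting law $\zeta_j$ of $q$ satisfies
$$\zeta_j\ge\frac3\Lambda\,\xi_x^{j,\hat\mu}\qquad\text{for all }x\in X,\ \hat\mu\in\mathcal M. \tag{14}$$

Define $U_{n'}=0$ and
$$U_j(\mu)=\min_{r\in\mathcal P}\sum_hr(h)\Big(\theta_{j+1}\Lambda^{j+1}|\mu^{\zeta_j,h}|+U_{j+1}(\mu^{\zeta_j,h})\Big).$$
Each $U_j$ is monotone and positively homogeneous. Since $\tau$ acts independently in different periods, this is Min's dynamic programming recursion against $\tau$ for the payoff $\sum_m\theta_m\Lambda^me^{S_{mL}}$. Hence
$$U_0(p)\le\sum_m\theta_m\Lambda^m\,\mathbb E^{\sigma,\tau}e^{S_{mL}}\le\sum_{m\ge1}e^{-m}\le1.$$

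We show by backward induction that $U_j\ge\Lambda^jV_j$. Let $\mu\ne0$ and $t=\max_x\mu(x)$. Round $\mu/t$ down, coordinatewise, to $\hat\mu\in\mathcal M$. Then $\hat\mu\le\mu/t\le2\hat\mu+2^{-i_0}$, and some coordinate of $\hat\mu$ equals $1$.

The coordinates of any $\alpha\in\mathcal K_j$ differ by a factor of at most $e^{n'L\bar c}$. Thus $\langle\mu,\alpha\rangle\le3t\langle\hat\mu,\alpha\rangle$, and so $V_j(\mu)\le3tV_j(\hat\mu)$. By (13), (14) and the induction hypothesis,
$$U_j(\mu)\ge tU_j(\hat\mu)\ge t\,\frac3\Lambda\,\Lambda^{j+1}V_j(\hat\mu)\ge\Lambda^jV_j(\mu).$$
In particular $V_0(p)\le1$. So some $\alpha\in\mathcal K_0$ satisfies $\alpha(x)\le1/p_*$ for all $x\in X_0$.

**Step 3: a max-plus strategy.** Min starts with this $\alpha$, and after $j$ rounds he holds a vector $\alpha\in\mathcal K_j$. He takes $r$ and $(\alpha_h)$ as in (12). The positive vectors $\varphi=\theta_j+\alpha$ and $\varphi_h=\theta_{j+1}+\alpha_h$ satisfy
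$$\varphi(x)\ge\sum_{h,x'}r(h)G_q(x,h,x')\varphi_h(x')\qquad\text{for all }x,q. \tag{15}$$

By Carathéodory's theorem, $r$ is a mixture of at most $|H|+1$ indicator vectors. Delete those of weight less than $1/(2|H|+2)$ and renormalize. This gives $r'\in\mathcal P$ with $r'\le2r$, and $r(h)\ge1/(2|H|+2)$ whenever $r'(h)>0$.

If $r'(h)G_q(x,h,x')>0$ for some $q$, put
$$M_h(x,x')=\min\Big(W,\ \log\frac{4\varphi(x)}{\varphi_h(x')}\Big).$$
Otherwise put $M_h(x,x')=-\infty$. By (15), each finite entry is at least $\log(p_*^L/|H|)\ge-W$. By (15) and (10),
$$\sum_{h,x'}r'(h)G_q(x,h,x')e^{-M_h(x,x')}\le\tfrac12+e^{L\bar c-W}\le1.$$
So $(r',(M_h))$ is a legal move. Min plays it, and after Max chooses $h$ he holds $\alpha_h$.

Along any path starting in $X_0$, the ratios $\varphi(x)/\varphi_h(x')$ telescope. For a consistent word $w$ of length $m\in[n,n']$, this gives
$$f(w)\le\log\frac{4^m}{p_*\theta_m}=m\big(g+1+\log(4\Lambda)\big)+\log\frac1{p_*}.$$
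The lemma follows. ∎

If $m=\lfloor N/L\rfloor\ge1$, then $|\mathrm{CE}_N/N-\mathrm{CE}_{mL}/(mL)|\le\bar cL/N$ for all strategies. Lemmas 8 and 9 therefore give, for integers $L\le s\le t$ with $t\ge2$,
$$\Big|\psi(s,t)-\frac1L\Gamma_L\big(\lfloor s/L\rfloor,\lfloor t/L\rfloor\big)\Big|\le\kappa\Big(\frac{\log t}L+\frac Ls\Big). \tag{16}$$

## 5. Proof of Theorem 1

For (a) and (c) we may assume $\gamma=1$ and $c\ge0$: replace $c$ by $\gamma c$ plus a constant, and exchange the players if $\gamma<0$. The same normalization applies to (b) when $\gamma>0$.

It suffices to consider $N\ge8$. Put
$$L=\lfloor\sqrt N\rfloor,\qquad n=\lfloor N/L\rfloor,\qquad n'=\lfloor N^2/L\rfloor .$$
The ratio $W/L$ does not depend on $L$. So, after division by $L$, the errors in Proposition 7 are at most $\kappa(\log N)^{-\nu}$. For $N\le s\le t\le N^4$, the error in (16) is at most $\kappa(\log N)/\sqrt N$.

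**(a)** We have $\psi(N,N)=v_N/N$. By (16) and Proposition 7(i),
$$\Big|\frac{v_{N'}}{N'}-\frac{v_N}N\Big|\le\kappa(\log N)^{-\nu}\qquad(N\le N'\le N^2).$$
Apply this along $N,N^2,N^4,\dots$. The errors sum to at most $\kappa(\log N)^{-\nu}\sum_{k\ge0}2^{-k\nu}$. So, with a larger $\kappa$, the bound holds for all $N'\ge N$. This proves (a).

**(b)** Let $\gamma>0$ and write $\psi_N=\psi(N,N^2)$. Since $n'\ge n^2$, Proposition 7(iii), Lemma 8 and (16) give
$$J\le\psi_N+\kappa(\log N)^{-\nu}.$$

For the reverse inequality take $\lambda=4N$. The interval $[\lambda n/2,\,2\lambda n']$ lies inside $[\lfloor N^2/L\rfloor,\lfloor N^4/L\rfloor]$. So Proposition 7(ii) and (16) give
$$\psi_N\le\psi_{N^2}+\kappa(\log N)^{-\nu}.$$
Iterate along $N,N^2,N^4,\dots$. The definitions give $\limsup_{N'\to\infty}\psi_{N'}\le J$, so $\psi_N\le J+\kappa(\log N)^{-\nu}$.

Now let $\gamma<0$. Clearly $J\ge v_\infty$. Let Min privately draw a horizon $N$ with probability $1/(N(N+1))$, and play optimally for that horizon. Then, for every $N$ and $\tau$,
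$$\mathbb Ee^{\gamma S_N}\ge \frac{e^{\gamma v_N}}{N(N+1)}.$$
Thus $\mathrm{CE}_N\le v_N+|\gamma|^{-1}\log(N(N+1))$, and $J\le v_\infty$.

**(c)** Fix weights $\phi_1,\dots,\phi_k\in[0,1]$. For $N$ divisible by $k$, split the $N$ stages into $k$ equal consecutive parts, and multiply the costs in part $i$ by $\phi_i$. Let $v_N^\phi$ be the value of this game. We first show that $v_N^\phi/N$ converges, by comparing it with a time-homogeneous auxiliary game.

In the auxiliary game, nature draws an index $j\in\{1,\dots,k\}$ uniformly at the start, and nobody observes it. With each action, Min privately names an index. The current *phase* $i$ is the largest index he has named so far. The original transitions and signals are unchanged, and the stage cost is
$$\phi_i\,c+k^2\bar c\,\big(\mathbf 1_{\{i=j\}}-1/k\big).$$
This is a finite game. Let $v'_N$ be its value.

Let $T_i$ be the time spent in phase $i$, and put $D=\max_i(T_i-N/k)\ge0$. Each phase boundary is within $kD$ of its scheduled position. So the total weighted cost differs from the scheduled one by at most $k^2\bar cD$.

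The index $j$ is independent of the play. Averaging the exponential of the total penalty over $j$ gives at least $e^{k^2\bar cD}/k$, and exactly $1$ if Min follows the schedule. Therefore
$$v_N^\phi-\log k\le v_N'\le v_N^\phi .$$
By (a), $v_N^\phi/N$ converges to $v'_\infty$.

Given $\delta>0$, choose integers $T,k$ and a step function $\phi$ with $\int_0^\infty|\phi(s)-e^{-s}|\,ds\le\delta$. We take $\phi$ to have rational values $\phi_i\in[0,1]$ on $k$ equal parts of $[0,T]$, and to vanish afterwards. Put $N=k\lfloor T/(k(1-\beta))\rfloor$. Comparing costs along each path gives
$$\limsup_{\beta\uparrow1}\,(1-\beta)\,|v^\beta-v_N^\phi|\le\bar c\,\delta.$$
So every limit point of $(1-\beta)v^\beta$ lies within $\bar c\delta$ of $Tv'_\infty$. Since $\delta$ is arbitrary, the limit exists.

**(d)** The numbers $v_N$ and $\psi(N,N^2)$ are minima, over a finite-dimensional simplex of mixed strategies, of explicit functions with computable Lipschitz constants. They can therefore be computed to any accuracy. The bounds in (a) and (b) tell us which $N$ to use. The proof of (c) reduces the discounted limit effectively to (a). ∎

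## 6. Proof of Theorem 2

**The case $\gamma>0$.** Normalize to $\gamma=1$ and let $g>J$. Some strategy satisfies $\sum_Ne^{-gN}\mathbb Ee^{S_N}<\infty$. It is a mixture of pure strategies, so some pure strategy $\sigma$ has the same property.

For a signal history $h$, let $\sigma_h$ be the continuation of $\sigma$ after $h$. Put
$$\alpha_h(x)=\sum_{N\ge0}e^{-gN}\,\mathbb E_x^{\sigma_h}e^{S_N}\in[1,\infty].$$
Then $\alpha_h(x)=1+e^{-g}\,\mathbb E[e^{c}\alpha_{hy}(x')]$, where the expectation is over one stage from $x$ under the action $\sigma(h)$.

We use Dickson's lemma, as is done for energy games in [13]. Applied to the vectors $\lfloor\varepsilon^{-1}\log\alpha_h\rfloor\in(\mathbb N\cup\{\infty\})^X$, it gives a finite set $F$ of histories such that every history $h$ has some $h^*\in F$ with $\alpha_{h^*}\le e^\varepsilon\alpha_h$. Add the empty history to $F$.

The controller has memory set $F$ and starts at the empty history. With memory $h$ it plays $\sigma(h)$, and on signal $y$ it moves to $(hy)^*$. Let $h_N$ be its memory after $N$ stages. Then
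$$e^{S_N-(g+\varepsilon)N}\alpha_{h_N}(x_{N+1})$$
is a supermartingale with finite initial mean. Since $\alpha_h\ge1$, the average cost is at most $g+\varepsilon$. This can be made arbitrarily close to $J$.

**The case $\gamma<0$.** We use an argument familiar from the joint spectral radius of nonnegative matrices. Fix $n$. For states reachable from the support of $p$, put
$$F(x,x')=\max_\sigma\mathbb E^\sigma_x\big[e^{\gamma S_n};\ x_{n+1}=x'\big].$$
Each maximum is attained by a pure strategy. With ordinary matrix powers,
$$e^{\gamma v_{nk}}\le\sum_{x,x'}p(x)F^k(x,x').$$
Decompose the paths in this sum into cycles and let $k\to\infty$. This shows that, along some cycle, the entries of $F$ have geometric mean at least $e^{\gamma nv_\infty}/|X|$.

The controller first plays a fixed action sequence that reaches this cycle with positive probability. It then repeats, in cyclic order, the maximizing $n$-stage strategies of the edges. Its average cost is at most $v_\infty+\log|X|/(|\gamma|n)$, and $v_\infty=J$.

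**Computation.** The average cost of a finite-state controller is $\gamma^{-1}\log\rho$. Here $\rho$ is the spectral radius of the transition matrix on reachable pairs (state, memory), weighted by $e^{\gamma c}$. This cost can be computed to any accuracy. Compute $J$ within $\varepsilon/4$ by Theorem 1. Then enumerate controllers, computing each cost within $\varepsilon/8$, until one is certified to be $\varepsilon$-optimal. The search ends, by the existence statement just proved. ∎

## 7. Proof of Theorem 3

The example encodes online bidding, whose optimal competitive ratio is $4$ [9]. We specify transitions by their log-weights. To obtain a POMDP, let $c(x,a)$ be the logarithm of the total outgoing weight, and normalize the weights to get $P$. For a pure strategy, $\mathbb Ee^{S_N}$ is then the total weight of the compatible paths of length $N$. Pure strategies suffice for $v_N$.

The states are $O,1,2,3,G,\bot,\top$, and the initial state is $O$. The signal tells only whether the new state is $O$. The actions are *wait*, *mark* and *quit*.

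| State | wait | mark | Log-weight under wait or mark | quit (log-weight $0$) |
|---|---|---|---|---|
| $1$ | $1$ | $1,\,2$ | $+1$ | $\bot$ |
| $2$ | $2$ | $3$ | $-3$ | $\bot$ |
| $3$ | $3,\,O$ | $\bot,\,O$ | $+1$ | $\bot$ |
| $G$ | $G$ | $G$ | $-3$ | $\top$ |

Under every action, $O$ leads to each of $1,2,3,G$ with log-weight $-15$. The states $\bot$ and $\top$ are absorbing, with log-weights $-3$ and $0$ respectively.

Number the stages after a departure from $O$ by $t=1,2,\dots$. Suppose the controller marks at times $t_1<t_2<\cdots$, and put $t_0=t_{-1}=0$. If he has not quit, and has made exactly $k-1$ marks before time $t$, then exactly one path first returns to $O$ at time $t$. Its log-weight is
$$-15+t-4(t_{k-1}-t_{k-2}). \tag{17}$$

**The limit is nonnegative.** Fix $\varepsilon>0$. We claim there is $T$ such that every sequence of waits and marks has a time $t\in[1/\varepsilon,T]$ with
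$$t-4(t_{k-1}-t_{k-2})\ge-\varepsilon t.$$
Otherwise, König's lemma gives an infinite sequence that violates this for all $t\ge1/\varepsilon$. That sequence must have infinitely many marks. For large $k$, the ratios $\rho_k=t_k/t_{k-1}>1$ then satisfy
$$(1+\varepsilon)\rho_k<4(1-1/\rho_{k-1})\le\rho_{k-1},$$
which is impossible.

Against any pure strategy, build one path as follows. After each departure from $O$, consider the controller's actions in the absence of a return. If he quits within $T$ stages, follow $G$ to $\top$. Otherwise return to $O$ at a time given by the claim. By (17), this excursion has log-weight at least $-16\varepsilon t$. The whole path has log-weight at least $-16\varepsilon N-O(T)$. Hence $v_\infty\ge0$.

**A known horizon does better.** Put $m=\lceil\log_2N\rceil$ and $\delta=1/(2m^2)$. For $0\le k\le m$ define
$$a_k=2^{k+2}\Big(k-\frac{k^2}{4m}\Big),\qquad t_k=\lceil a_k\rceil-k.$$
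The $t_k$ increase, with $t_0=0$, $t_1\le7$ and $t_m\ge N$. For $k\ge2$,
$$a_k-4a_{k-1}+4a_{k-2}=-\frac{2^{k+2}}{2m}\le-\delta t_k.$$
Accounting for the rounding, and checking $k=1$ directly, we get
$$(1+\delta)t_k-4(t_{k-1}-t_{k-2})\le12-k\qquad(1\le k\le m). \tag{18}$$

When the state is $O$ with $n\le N$ stages left, the controller marks at the times $t_k$ and waits at other times. If no return occurs by time $\lfloor n/2\rfloor$, he quits. Let $Z_n$ be the resulting total weight. We show by induction that $Z_n\le e^{-\delta n}$, starting from $Z_0=1$.

At most $n+4$ paths never return to $O$, and each has log-weight at most $-9-n$. Their total weight is at most $\frac12e^{-\delta n}$.

A first return at time $t$ leaves $n-1-t$ stages. Use (17) and the induction hypothesis, and sum a geometric series over each interval $t_{k-1}<t\le t_k$. By (18), the returning paths have total weight at most
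$$e^{-\delta n}\,e^{\delta-15}\cdot2\sum_{k\ge1}e^{12-k}\le\tfrac12e^{-\delta n}.$$
This completes the induction. Thus $v_N/N\le-\delta$, while $v_\infty\ge0$. ∎

## References

1. A. Asadi, K. Chatterjee, D. Lurie. The complexity of approximating the value in revealing POMDPs with long-run average objectives. arXiv:2609.01099.
2. E. Asarin, J. Cervelle, A. Degorre, C. Dima, F. Horn, V. Kozyakin. Entropy games and matrix multiplication games. arXiv:1506.04885.
3. N. Bäuerle, U. Rieder. Partially observable risk-sensitive Markov decision processes. *Math. Oper. Res.* 42 (2017).
4. A. Bhabak, S. Saha. Partially observable discrete-time discounted Markov games with general utility. arXiv:2211.07888.
5. R. Cavazos-Cadena, D. Hernández-Hernández. Successive approximations in partially observable controlled Markov chains with risk-sensitive average criterion. *Stochastics* 77 (2005).
6. R. Cavazos-Cadena, D. Hernández-Hernández. Discounted approximations for risk-sensitive average criteria in Markov decision chains with finite state space. *Math. Oper. Res.* 36 (2011).
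7. K. Chatterjee, D. Lurie, R. Saona, B. Ziliotto. Approximating the uniform value in hidden stochastic games with Doeblin condition. arXiv:2602.06480.
8. K. Chatterjee, R. Saona, B. Ziliotto. Finite-memory strategies in POMDPs with long-run average objectives. *Math. Oper. Res.* 47 (2022).
9. M. Chrobak, C. Kenyon-Mathieu. Competitiveness via doubling. *SIGACT News* 37 (2006).
10. T. Colcombet. A combinatorial theorem for trees. ICALP 2007.
11. T. Colcombet, L. Daviaud. Approximate comparison of distance automata. STACS 2013.
12. L. Daviaud, P. Guillon, G. Merlet. Comparison of max-plus automata and joint spectral radius of tropical matrices. arXiv:1612.02647.
13. A. Degorre, L. Doyen, R. Gentilini, J.-F. Raskin, S. Toruńczyk. Energy and mean-payoff games with imperfect information. CSL 2010.
14. G. B. Di Masi, Ł. Stettner. Risk sensitive control of discrete time partially observed Markov processes with infinite horizon. *Stochastics Stochastics Rep.* 67 (1999).
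15. W. H. Fleming, D. Hernández-Hernández. Risk-sensitive control of finite state machines on an infinite horizon II. *SIAM J. Control Optim.* 37 (1999).
16. E. Günther, O. Maurer, N. Megow, A. Wiese. A new approach to online scheduling: approximating the optimal competitive ratio. SODA 2013.
17. M. R. James, J. S. Baras, R. J. Elliott. Risk-sensitive control and dynamic games for partially observed discrete-time nonlinear systems. *IEEE Trans. Automat. Control* 39 (1994).
18. O. Madani, S. Hanks, A. Condon. On the undecidability of probabilistic planning and related stochastic optimization problems. *Artificial Intelligence* 147 (2003).
19. J.-F. Mertens. Repeated games. *Proc. International Congress of Mathematicians*, Berkeley, 1986.
20. J.-F. Mertens, S. Sorin, S. Zamir. *Repeated Games*. Cambridge University Press, 2015.
21. D. Rosenberg, E. Solan, N. Vieille. Blackwell optimality in Markov decision processes with partial observation. *Ann. Statist.* 30 (2002).
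22. B. Ziliotto. Zero-sum repeated games: counterexamples to the existence of the asymptotic value and the conjecture maxmin $=\lim v_n$. *Ann. Probab.* 44 (2016).
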